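\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\cD{{\mathcal D}}
\newcommand\cS{{\mathcal S}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\Rm{{\rm Rm}}
\newcommand\Id{{\rm Id}}
\newcommand\db{\bar\partial}

\title{On the $C^0$-stability of complex structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Kuranishi's completeness theorem and the Kodaira--Spencer stability theorem for K\"ahler manifolds hold for complex structures which are close only in the $C^0$-norm. The same parabolic method solves the Beltrami system on $\C^n$ for small bounded coefficients under a weak integrability condition. It also gives the Newlander--Nirenberg theorem for continuous structures of Sobolev class $H^s$, $s>1/2$.
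\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J_0)$ be a compact complex manifold of complex dimension $n$ with a Hermitian metric $g$. An almost complex structure $J$ near $J_0$ is encoded by its Beltrami differential
$$
\varphi=(J+J_0)^{-1}(J_0-J)\,,
$$
which we regard as a $(0,1)$-form with values in $T^{1,0}M$. The structure $J$ is integrable exactly when
\begin{equation}\label{MC}
\db\varphi+\tfrac12[\varphi,\varphi]=0\,.
\end{equation}
The solutions of \eqref{MC} which are small in a high Sobolev norm and satisfy $\db^*\varphi=0$ form the \emph{Kuranishi space} $\cK$. Harmonic projection embeds $\cK$ as an analytic subset of a neighbourhood of $0$ in $H^1(M,T^{1,0}M)$, and $\cK$ is the base of a holomorphic family with central fibre $(M,J_0)$. Local deformation theory rests on the following result.

\begin{theorem}[Kuranishi \cite{Ku}, Kodaira and Spencer \cite{KS}]\label{classical}
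There exist $k\in\mathbb N$ and $\delta>0$ such that every complex structure $J$ with $\|J-J_0\|_{C^k}<\delta$ is isotopic to an element of $\cK$. If $J_0$ admits a K\"ahler metric, then so does every element of $\cK$ sufficiently near $J_0$.
\end{theorem}

(When $\cK$ is singular, the second assertion follows from \cite{KS} by pulling the family back to a resolution of $\cK$.)

For $n=1$ no control on the derivatives of $J$ is needed. The Beltrami equation can be solved for bounded measurable coefficients \cite{Mo,AB}, and this is the analytic basis of Teichm\"uller theory. The present paper deals with the problem of whether such an $L^\infty$ theory exists for $n\geq2$, where the Beltrami system is overdetermined.

To our knowledge, all earlier results need some quantitative smoothness of $J$. Hill and Taylor \cite{HT} extended the Newlander--Nirenberg theorem \cite{NN} to structures of class $C^\alpha$, $\alpha>1/2$, and to certain Sobolev classes contained in H\"older spaces. The global theorem of Gan and Gong \cite{GG} on strictly pseudoconvex domains assumes closeness in a norm stronger than $C^1$. A bound on $\sup|\varphi|$ is enough to deform holomorphic $n$-forms on K\"ahler manifolds \cite{LRY,LiuZhu}, but that method does not produce coordinates.

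The K\"ahler part of the problem is a case of a question of Streets and Tian \cite{ST1}, see also \cite{LZ}. They ask whether a compact complex manifold tamed by a symplectic form must be K\"ahler, and a K\"ahler form for $J_0$ tames every $J$ which is $C^0$-close to $J_0$.

Our main result is that Theorem \ref{classical} is true with $k=0$.

\begin{theorem}\label{main}
Let $(M,J_0)$ be a compact complex manifold. There exist $\delta>0$ and constants $C_l$ with the following property. If $J$ is a smooth complex structure on $M$ with
$$
\|J-J_0\|_{C^0}<\delta\,,
$$
then there is a diffeomorphism $u$, isotopic to the identity, such that $u^*J\in\cK$ and
$$
\|u^*J-J_0\|_{C^l}\leq C_l\,\|J-J_0\|_{C^0}\quad\mbox{for every }l\in\mathbb N\,.
$$
If $J_0$ admits a K\"ahler metric, then so does $J$. If $H^1(M,T^{1,0}M)=0$, then $(M,J)$ is biholomorphic to $(M,J_0)$.
\end{theorem}

In particular, the $C^0$ and $C^\infty$ topologies induce the same topology on the Teichm\"uller space of any compact manifold.

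The estimates behind Theorem \ref{main} survive for non-smooth structures. Let now $J_0$ be the standard structure of $\C^n$ and let $B_R$ be the ball of radius $R$ centred at $0$. For a measurable almost complex structure $J$ with $|J-J_0|\leq\epsilon$ we consider two weak forms of integrability:
\begin{enumerate}
\item[(A)] $J$ is the almost everywhere limit of smooth integrable structures $J_\nu$ with $|J_\nu-J_0|\leq\epsilon$;
\item[(B)] $J\in H^s_{\rm loc}$ and the Nijenhuis tensor $N_J$ vanishes as a distribution.
\end{enumerate}
Here $H^s=W^{s,2}$. Since $N_J$ is bilinear in $J$ and $\partial J$, condition (B) makes sense for $s\geq1/2$.

\begin{theorem}\label{local}
Fix $s>1/2$ and $p>2n$. There exist $\epsilon_1=\epsilon_1(n,s,p)>0$ and $C=C(n)$ such that the following holds. Let $J$ be a measurable almost complex structure on $B_4$ with $|J-J_0|\leq\epsilon\leq\epsilon_1$ which satisfies {\rm (A)} or {\rm (B)}. Then there is a homeomorphism $w$ from $B_1$ onto an open subset of $\C^n$ such that
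\begin{enumerate}[(i)]
\item $w\in W^{1,p}(B_1)$, $dw\circ J=i\,dw$ almost everywhere, and $|w(z)-z|\leq C\epsilon$;
\item $w$ and $w^{-1}$ are H\"older continuous with exponent $1-C\epsilon$;
\item every $W^{1,p}_{\rm loc}$ solution of $du\circ J=i\,du$ on an open subset of $B_1$ is a holomorphic function of $w$.
\end{enumerate}
\end{theorem}

The constant $\epsilon_1$ does not depend on the $H^s$-norm of $J$. A continuous $J$ becomes close to $J_0$ near any given point after an affine change of coordinates. Hence \emph{every continuous almost complex structure of class $H^s_{\rm loc}$, $s>1/2$, with $N_J=0$ has a holomorphic atlas of class $W^{1,p}$}. No modulus of continuity is required, and the structures of class $C^\alpha$, $\alpha>1/2$, are included. We also obtain a measurable Riemann mapping theorem in several variables.

\begin{theorem}\label{global}
Fix $s>1/2$ and $p>2n$. There exists $\epsilon>0$ such that, if $J$ is a measurable almost complex structure on $\C^n$ with $|J-J_0|\leq\epsilon$ which satisfies {\rm (A)} or {\rm (B)}, then there is a homeomorphism $w\colon\C^n\to\C^n$ of class $W^{1,p}_{\rm loc}$ with $dw\circ J=i\,dw$. In particular, a smooth complex structure on $\R^{2n}$ which is uniformly $\epsilon$-close to $J_0$ is biholomorphic to $\C^n$.
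\end{theorem}

We do not treat large coefficients or the endpoint $s=1/2$, and we answer the question of Streets and Tian only in a $C^0$-neighbourhood of a K\"ahler structure.

\smallskip
The strategy comes from the proof by Bedulli and Vezzoni \cite{BV} of the stability of the anomaly flow. That flow is parabolic only because of an integrability condition in the sense of Hamilton \cite{Ha}. Its velocity is orthogonal to the kernel of the linearization, and therefore decays exponentially. We apply this scheme to flows
$$
\tfrac{\partial}{\partial t}J=-\cL_{X(J)}J
$$
which move $J$ by diffeomorphisms. The integrability condition is now $N_J=0$.

The argument of \cite{BV} needs initial data which are small in $C^\infty$, so the main work is to reach that regime from a $C^0$ bound. We choose $X(J)$ so that, modulo $N_J$, the flow has a \emph{scalar} principal part. The maximum principle then controls $|J-J_0|$, and the flow converts this control into bounds on all derivatives. This is stated in section \ref{flow} and proved in the last section. In section \ref{compact} the decay of the velocity carries $J$ into $\cK$, and in section \ref{rough} we pass to non-smooth data.

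Smoothing of $C^0$-small data by a flow is modelled on the work of Simon \cite{Si} and of Koch and Lamm \cite{KL} on the Ricci--DeTurck flow. See \cite{BG} for the limiting homeomorphisms in that setting, and \cite{LL} for a recent $C^0$-stability theorem for the Laplacian flow of $G_2$-structures.

\bigskip
\noindent{\em Notation.} The symbols $\nabla$ and $\Rm$ denote the Levi-Civita connection and the curvature of $g$. We write $A*B$ for a universal sum of contractions of $A\otimes B$ with copies of $g$, $g^{-1}$, $J$ and $J_0$. The constant $C$ may change from line to line.

\section{A smoothing result for a flow of almost complex structures}\label{flow}

Let $(M,J_0,g)$ be a complete Hermitian manifold of \emph{bounded geometry}. This means that the injectivity radius is positive and that $\Rm$ and $J_0$ have bounded covariant derivatives of all orders. Given an almost complex structure $J$, we put $h=J-J_0$ and
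$$
a^{ij}=\tfrac12\big(g^{ij}+J^i_pJ^j_q\,g^{pq}\big)\,,\qquad
b^{ij}=J^i_p\,a^{pj}=\tfrac12\big(J^i_p\,g^{pj}-J^j_p\,g^{pi}\big)\,.
$$
Thus $a\geq\frac12g^{-1}$ and $b$ is skew. For a local frame $\{e_i\}$ with dual frame $\{e^i\}$, define ${\rm End}(TM)$-valued $1$-forms $\theta^i$ and vector fields $v^i$ by
$$
\theta^i(U)=e^i(JU)\,\Id-e^i(U)\,J\,,\qquad v^i=b^{il}e_l\,.
$$
They give two first order operators on $TM$-valued forms,
$$
\cD A=\theta^i\wedge\nabla_iA\,,\qquad \cS A=\iota_{v^i}\nabla_iA\,.
$$
Let $N(U,V)=[JU,JV]-J[JU,V]-J[U,JV]-[U,V]$ be the Nijenhuis tensor of $J$. Expanding the brackets in terms of $\nabla$ gives
\begin{equation}\label{basic}
N=\cD J\,,\qquad -\cL_UJ=\cD U-\nabla_UJ\,.
\end{equation}

We study the flow
\begin{equation}\label{theflow}
\tfrac{\partial}{\partial t}J=-\cL_XJ+\tfrac12\big(\cS N+J\circ\cS N\circ J\big)\,,\qquad X=\cS h\,.
\end{equation}
The right-hand side anticommutes with $J$, so \eqref{theflow} is a flow of almost complex structures, and $J_0$ is stationary. Suppose that $N\equiv0$ and let $f_{\tau,t}$ be the flow of $X$ from time $\tau$ to time $t$. Then
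\begin{equation}\label{pullback}
f_{\tau,t}^*J(t)=J(\tau)\,.
\end{equation}
We set $P=\frac{\partial}{\partial t}-a^{ij}\nabla_i\nabla_j$.

\begin{theorem}\label{smoothing}
There are constants $\epsilon_0>0$, $C$ and $C_l$, depending only on $(M,J_0,g)$, with the following property. Let $J(0)$ be a smooth almost complex structure with bounded covariant derivatives of all orders and $|J(0)-J_0|\leq\epsilon\leq\epsilon_0$. Then \eqref{theflow} has a solution on $M\times[0,1]$ with bounded derivatives of all orders. Moreover:
\begin{enumerate}[(i)]
\item $|\nabla^lh|\leq C_l\,\epsilon\,t^{-l/2}$ for every $l\geq0$;
\item $|PN|\leq C(1+|\nabla h|)|\nabla N|+C(1+|\nabla h|^2+|\nabla^2h|)|N|$, and $N\equiv0$ if $J(0)$ is integrable;
\item if $r\leq1$ and $|\nabla^lh(0)|\leq Kr^{-l}$ for $l=1,2,3$, then $|\nabla h|^2+|\nabla^2h|\leq C_Kr^{-2}$ for $t\leq c_Kr^2$, where $C_K,c_K>0$ do not depend on $r$;
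\item if $\eta\in C^\infty_c(M)$ and $\xi$ is a smooth section of ${\rm End}(TM)$ with $|\xi|\leq\epsilon$, then
$$
\int_M\eta^2|h(t)-\xi|^2\leq\int_M\eta^2|h(0)-\xi|^2+C(\eta,\xi)\,t\,.
$$
\end{enumerate}
\end{theorem}

\begin{rem}
The term $-\cL_XJ$ is parabolic only in the directions allowed by the linearization of $N=0$, as in \cite[Section 5]{Ha}. The second term of \eqref{theflow} extends it to a strictly parabolic operator, which lets us start from non-integrable approximations. Divergences of $N$ already appear in the flows of \cite{LW,ST2}, and $X$ is a variant of the Hermitian tension field of \cite{JY}.
\end{rem}

\section{Proof of Theorem \ref{main}}\label{compact}

In this section $M$ is compact, and real vector fields are identified with their $(1,0)$-parts with respect to $J_0$. If $J$ varies by $\cL_YJ$, then $\varphi$ varies by
$$
E_\varphi Y=-\db Y+R_\varphi Y\,.
$$
Indeed, at $J_0$ the differential of $J\mapsto\varphi$ is $\frac12J_0$, and $(\cL_YJ_0)Z=2i\,\db_ZY$ for $Z\in T^{0,1}M$. The remainder $R_\varphi Y$ is linear in $(Y,\nabla Y)$. Its coefficients are smooth functions of $(\varphi,\nabla\varphi)$ which vanish at $(0,0)$, and those of $\nabla Y$ depend only on $\varphi$. Fix $k=n+6$. For $\varphi$ small in $H^{k+1}$ we then have
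\begin{equation}\label{remainder}
\|R_\varphi Y\|_{H^k}\leq C\|\varphi\|_{H^{k+1}}\|Y\|_{H^{k+1}}\,.
\end{equation}

The next lemma is a parabolic version of Kuranishi's gauge fixing. Its proof follows the scheme of \cite{BV}.

\begin{lemma}\label{decay}
Let $J_1$ be a smooth complex structure whose Beltrami differential has sufficiently small $H^{k+1}$-norm $\epsilon$. Then the flow
\begin{equation}\label{second}
\tfrac{\partial}{\partial t}J=\cL_YJ\,,\qquad Y=\db^*\varphi\,,\qquad J(0)=J_1
\end{equation}
has a solution for all $t\geq0$. It converges to a structure $J_\infty\in\cK$ isotopic to $J_1$, and $\|J_\infty-J_0\|_{C^l}\leq C_l\epsilon$ for every $l$.
\end{lemma}

\begin{proof}
We look for $J(t)=u_t^*J_1$, where $u_0=\Id$ and $\partial_tu=du\big(Y(u^*J_1)\big)$. This is a quasilinear second order system for $u$. Its symbol is conjugate, through $du$, to the symbol of $\db^*E_\varphi$. For $|\varphi|$ small the latter is close to the scalar symbol of $-\square$, where $\square=\db^*\db$. So the system is parabolic. It has a smooth short-time solution, which continues as long as $|\varphi|$ stays small and $u$, $u^{-1}$ stay bounded in $C^3$.

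Fix a small $\delta_0>0$ and consider an interval $[0,T)$ on which $\|\varphi\|_{H^{k+1}}\leq\delta_0$. The velocity field solves the linear equation
$$
\tfrac{\partial}{\partial t}Y=-\square Y+\db^*R_\varphi Y\,.
$$
It lies in the image of $\db^*$, so it is orthogonal to $\ker\square$ at every time. On $(\ker\square)^\perp$ the quantity $\|Y\|_j^2=\langle\square^jY,Y\rangle_{L^2}$ is equivalent to $\|Y\|_{H^j}^2$. Let $\lambda$ be the first positive eigenvalue of $\square$. By \eqref{remainder},
$$
\frac{d}{dt}\|Y\|_k^2\leq-2\|Y\|_{k+1}^2+2\|Y\|_{k+1}\|\db^*R_\varphi Y\|_{k-1}
\leq-(2-C\delta_0)\|Y\|^2_{k+1}\leq-\lambda\|Y\|_k^2\,.
$$
Hence $\|Y(t)\|_{H^k}\leq C\epsilon\,e^{-\lambda t/2}$. Since $\|\partial_t\varphi\|_{L^2}\leq C\|Y\|_{H^1}$, we get $\|\varphi(t)\|_{L^2}\leq C\epsilon$.

Each $J(t)$ is integrable. The elliptic estimate for $\db+\db^*$ and \eqref{MC} therefore give
$$
\|\varphi\|_{H^{k+1}}\leq C\big(\|Y\|_{H^k}+\|\varphi\|_{L^2}+\|\varphi\|^2_{H^{k+1}}\big)\,.
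$$
For $\delta_0$ small this yields $\|\varphi\|_{H^{k+1}}\leq C\epsilon$, which is less than $\delta_0/2$ when $\epsilon$ is small. Moreover $u_t^{-1}$ is the flow of $-Y$, and $Y$ decays exponentially in $C^5$. Thus $u_t$ and $u_t^{-1}$ are bounded in $C^4$ independently of $T$.

It follows that the solution exists for all time, and that $u_t$ converges in $C^3$ to a diffeomorphism $u_\infty$. The Beltrami differential $\varphi_\infty$ of $J_\infty=u_\infty^*J_1$ satisfies \eqref{MC}, $\db^*\varphi_\infty=0$ and $\|\varphi_\infty\|_{H^{k+1}}\leq C\epsilon$. So it solves
$$
(\db\db^*+\db^*\db)\varphi_\infty+\tfrac12\db^*[\varphi_\infty,\varphi_\infty]=0\,,
$$
which is elliptic because $\varphi_\infty$ is small. Elliptic regularity shows that $\varphi_\infty$ is smooth, with $\|\varphi_\infty\|_{C^l}\leq C_l\epsilon$. Finally $u_\infty$ is a biholomorphism from $(M,J_\infty)$ to $(M,J_1)$, hence smooth. It is isotopic to the identity because it is a $C^1$-limit of the $u_t$.
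\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
Put $\epsilon=\|J-J_0\|_{C^0}$ and solve \eqref{theflow} with $J(0)=J$. By Theorem \ref{smoothing} and \eqref{pullback}, the structure $J(1)$ is isotopic to $J$ and satisfies $\|J(1)-J_0\|_{C^{k+1}}\leq C\epsilon$. Lemma \ref{decay} with $J_1=J(1)$ gives the diffeomorphism $u$ and the estimates. After decreasing $\delta$, the K\"ahler assertion follows from the second part of Theorem \ref{classical}. If $H^1(M,T^{1,0}M)=0$, then $\cK=\{J_0\}$.
\end{proof}

\section{Proof of Theorems \ref{local} and \ref{global}}\label{rough}

We may assume $s<1$. We first show that a structure satisfying (B) has almost integrable approximations. The estimate is a commutator bound of the kind introduced in \cite{CET}.

\begin{lemma}\label{mollify}
Let $J$ satisfy {\rm (B)} on $B_4$, with $|J-J_0|\leq\epsilon$ small. For $0<r<1/4$ there are smooth almost complex structures $J_r$ on $\bar B_3$, converging to $J$ almost everywhere as $r\to0$, such that
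$$
|J_r-J_0|\leq C\epsilon\,,\qquad|\partial^lJ_r|\leq C_l\,r^{-l}\,,\qquad\int_{B_3}|N_{J_r}|\,dx\leq C(J)\,r^{2s-1}\,.
$$
\end{lemma}

\begin{proof}
Let $\chi$ be an even mollifier supported in $B_1$, and let a tilde denote mollification at scale $r$. Put
$$
E=\tilde J^2+\Id\,,\qquad J_r=\tilde J\,(\Id-E)^{-1/2}\,.
$$
Then $J_r^2=-\Id$, and only the last estimate needs a proof.

Write $N_J=\cN(J,\partial J)$, with $\cN$ a constant bilinear map. Fix $x\in B_3$ and rescale so that $x=0$ and $r=1$. Let $v=J-\tilde J(0)$, and let $m$ be the Gagliardo $H^s$-seminorm of $v$ on $B_2$. Since $\int v\chi=0$, the Poincar\'e inequality gives $\|v\|_{H^s(B_2)}\leq Cm$.

From $J^2=-\Id$ we get $E=\tilde v^2-\widetilde{v^2}$. So $E$ and $\partial E$ are $O(m^2)$ at $0$, and the same is true of $J_r-\tilde J$ and its first derivatives. Using $N_J=0$ and $s>1/2$, we also have
$$
\cN(\tilde J,\partial\tilde J)(0)=\big\langle\cN(\tilde J(0),\partial J),\chi\big\rangle=-\big\langle\cN(v,\partial v),\chi\big\rangle=O(m^2)\,.
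$$
Hence $|N_{J_r}(0)|\leq Cm^2$. In the original scale this reads
$$
|N_{J_r}(x)|\leq Cr^{2s-1-2n}\iint_{B(x,2r)\times B(x,2r)}\frac{|J(y)-J(z)|^2}{|y-z|^{2n+2s}}\,dy\,dz\,,
$$
and we conclude by integrating over $x\in B_3$.
\end{proof}

From now on $M=B_3$, with the hyperbolic metric $g=\rho^{-2}g_{\rm Eucl}$, where $\rho=1-|z|^2/9$. In the orthonormal frame $\{\rho\,\partial_i\}$ the connection coefficients are smooth on $\bar B_3$. Therefore $(M,J_0,g)$ has bounded geometry, and every almost complex structure which is smooth on $\bar B_3$ has bounded covariant derivatives. The norm of $J-J_0$ is the same for $g$ and for $g_{\rm Eucl}$.

\begin{lemma}\label{family}
Let $J$ be as in Theorem $\ref{local}$, with $\epsilon_1$ small. There is a smooth solution $J(t)$ of \eqref{theflow} on $M\times(0,1]$ such that $N\equiv0$, $|\nabla^lh|\leq C_l\epsilon\,t^{-l/2}$ for all $l$, and $J(t)\to J$ in $L^2_{\rm loc}$ as $t\to0$.
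\end{lemma}

\begin{proof}
Apply Theorem \ref{smoothing} to the structures $J_\nu$ in case (A), and to the structures $J_r$ in case (B). By part (i), a subsequence of the solutions converges locally smoothly on $M\times(0,1]$ to a solution with the stated bounds. Part (iv) passes to the limit and gives
$$
\limsup_{t\to0}\|\eta\,(J(t)-J)\|_{L^2}\leq2\,\|\eta\,(J-J_0-\xi)\|_{L^2}\,.
$$
The right-hand side can be made arbitrarily small by the choice of $\xi$. In case (A) we have $N\equiv0$ by part (ii), so it remains to prove $N\equiv0$ in case (B).

Consider the solution starting from $J_r$. Set
$$
q=s+\tfrac12\in(1,2)\,,\qquad W(t)=1+\sup_M\big(|\nabla h|^2+|\nabla^2h|\big)\,,\qquad\Phi=(|N|^2+\kappa)^{q/2}\,,
$$
where $\kappa>0$. Part (ii) and Young's inequality give
$$
P\Phi\leq q\,(|N|^2+\kappa)^{q/2-1}\Big(-(q-1)\,a^{ij}\langle\nabla_iN,\nabla_jN\rangle+|N||PN|\Big)\leq C_qW\Phi\,.
$$
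We integrate against the finite measure $dx=\rho^{2n}dV_g$. Integration by parts is allowed, since $g$ is complete and $\Phi$, $a$, $\nabla\log\rho$ have bounded derivatives. As $|\nabla_j\nabla_i(a^{ij}\rho^{2n})|\leq CW\rho^{2n}$, we obtain $\frac{d}{dt}\int\Phi\,dx\leq C_qW\int\Phi\,dx$. Letting $\kappa\to0$, we see that $y(t)=\int_M|N|^q\,dx$ satisfies
$$
y(t)\leq y(0)\exp\Big(C_q\int_0^tW\Big)\,.
$$

By part (iii), $W\leq Cr^{-2}$ on $[0,cr^2]$. By part (i), $W\leq C(1+\epsilon/t)$ on $(0,1]$. Hence $\int_0^1W\leq C+C\epsilon\log(1/r)$. On the other hand, Lemma \ref{mollify} gives
$$
y(0)\leq\sup|N_{J_r}|^{q-1}\int_M|N_{J_r}|\,dx\leq C(J)\,r^{1-q}\,r^{2s-1}=C(J)\,r^{s-1/2}\,.
$$
Thus $y(t)\leq C(J)\,r^{s-1/2-C'\epsilon}$, where $C'$ depends only on $n$ and $s$. If $C'\epsilon_1<s-\frac12$, this tends to $0$ with $r$, and the limit solution has $N\equiv0$.
\end{proof}

We also need the classical Newlander--Nirenberg theorem with an estimate. We recall H\"ormander's argument \cite[\S5.7]{Ho}.

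\begin{lemma}\label{chart}
If $J'$ is a smooth complex structure on $\bar B_{5/2}$ and $\epsilon'=\|J'-J_0\|_{C^4}$ is small, then there is a $J'$-holomorphic map $\psi\colon B_2\to\C^n$ with $\|\psi-\Id\|_{C^1}\leq C\epsilon'$.
\end{lemma}

\begin{proof}
The form $\omega=i\partial_{J'}\db_{J'}|z|^2$ is K\"ahler and $C\epsilon'$-close in $C^3$ to the Euclidean form. So $(B_{5/2},J')$ is Stein and ${\rm Ric}(\omega)+\omega\geq\frac12\omega$. The $L^2$-estimate with weight $e^{-|z|^2}$ \cite{Ho,De} gives functions $u^j$ with $\db_{J'}u^j=\db_{J'}z^j$ and $\|u^j\|_{L^2}\leq C\epsilon'$. By interior elliptic estimates $\|u^j\|_{C^1(B_2)}\leq C\epsilon'$, and we take $\psi^j=z^j-u^j$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{local}$]
Let $J(t)$ be given by Lemma \ref{family}. Then $|X|\leq C\epsilon\,t^{-1/2}$ and $|\nabla X|\leq C\epsilon/t$. The maps $f_t=f_{t,1}$ are therefore diffeomorphisms of $M$, and $f_t$, $f_t^{-1}$ have Lipschitz constant at most $t^{-C\epsilon}$. For $\tau<t$ we have $f_\tau=f_t\circ f_{\tau,t}$, and $f_{\tau,t}$ moves points by at most $C\epsilon\sqrt t$. Hence
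$$
\sup_M\,{\rm dist}(f_\tau,f_t)+\sup_M\,{\rm dist}(f_\tau^{-1},f_t^{-1})\leq C\epsilon\,t^{1/2-C\epsilon}\,.
$$
So $f_t$ and $f_t^{-1}$ converge uniformly, as $t\to0$, to mutually inverse homeomorphisms $f$ and $f^{-1}$, which move points by at most $C\epsilon$. For two points at distance $d\leq1$, comparison with $f_t^{\pm1}$ at $t=d^2$ shows that their images under $f^{\pm1}$ are at distance at most $Cd^{1-C\epsilon}$.

Let $\psi$ be given by Lemma \ref{chart} for $J'=J(1)$. It is a bi-Lipschitz embedding of $B_2$. On $B_{3/2}$ put
$$
w_t=\psi\circ f_t\,,\qquad w=\psi\circ f\,.
$$
Then $w$ is an open embedding which satisfies (ii) and $|w(z)-z|\leq C\epsilon$.

By \eqref{pullback}, $dw_t\circ J(t)=i\,dw_t$. Consequently $|\db w_t|\leq C\epsilon|dw_t|$, where $\db$ refers to $J_0$. Let $\zeta\in C_c^\infty(B_{3/2})$ be equal to $1$ on $B_1$. The Calder\'on--Zygmund inequality gives
$$
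\|d(\zeta w_t)\|_{L^p}\leq C_p\|\db(\zeta w_t)\|_{L^p}\leq C_p\,C\epsilon\,\|d(\zeta w_t)\|_{L^p}+C_p\,C\sup|w_t|\,.
$$
For $\epsilon_1$ small, $w_t$ is thus bounded in $W^{1,p}(B_1)$, and it converges weakly to $w$. The structures $J(t)$ are bounded, so they converge to $J$ in $L^m(B_1)$ for every $m<\infty$. We can therefore pass to the limit in the equation, and (i) follows.

Finally let $u\in W^{1,p}_{\rm loc}(U)$ solve $du\circ J=i\,du$, and let $V\Subset w(U)$ be open. For small $t$ the sets $w_t^{-1}(V)$ lie in a fixed compact set $U'\subset U$. Since $w_t$ is $J(t)$-holomorphic,
$$
|\db(u\circ w_t^{-1})|\leq C\,\big(|J(t)-J|\,|du|\big)\circ w_t^{-1}\cdot|dw_t^{-1}|\,.
$$
A change of variables and Cramer's rule give
$$
\int_V|\db(u\circ w_t^{-1})|\leq C\int_{U'}|J(t)-J|\,|du|\,|dw_t|^{2n-1}\,dx\,.
$$
This tends to $0$ by H\"older's inequality, because $p>2n$. As $u$ is continuous, $u\circ w_t^{-1}\to u\circ w^{-1}$ uniformly on $V$. Hence $u\circ w^{-1}$ is holomorphic, which is (iii).
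\end{proof}

\begin{rem}
Suppose that a smooth almost complex structure $J$ is a locally uniform limit of smooth integrable ones. Then the local charts $w$ are smooth by elliptic regularity, and $dw$ is invertible on a dense set by Sard's theorem. So $J$ is integrable.
\end{rem}

The passage from balls to $\C^n$ uses the linearization argument for basins of attraction, as in \cite{Wo}.

\begin{proof}[Proof of Theorem $\ref{global}$]
The hypotheses are invariant under dilations. For every $j\geq0$, Theorem \ref{local} thus gives a $J$-holomorphic open embedding $F_j\colon B_{2^j}\to\C^n$ with $F_j(0)=0$ and $|F_j-\Id|\leq C\epsilon\,2^j$. By degree theory its image contains the ball of radius $\frac34\,2^j$. On this ball the map $T_j=F_{j+1}\circ F_j^{-1}$ is holomorphic by (iii), fixes $0$, and satisfies $|T_j-\Id|\leq C\epsilon\,2^j$. Put $A_j=dT_j(0)$. The Cauchy estimates give, on $B_{2^{j-1}}$,
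$$
|dT_j-\Id|\leq\sigma\,,\qquad|T_j(z)-A_jz|\leq\sigma\,2^{-j}|z|^2\,,\qquad\mbox{with }\sigma=C\epsilon\,.
$$
Take $\epsilon$ so small that $\lambda=(1-\sigma)^{-1}$ satisfies $\lambda^3<3/2$. For $l\geq j$ the maps
$$
\Phi_{j,l}=(A_{l-1}\cdots A_j)^{-1}\,T_{l-1}\circ\dots\circ T_j\,,\qquad\Phi_{j,j}=\Id\,,
$$
are defined on $B_{2^{j-1}}$, and
$$
|\Phi_{j,l+1}(z)-\Phi_{j,l}(z)|\leq\lambda^{l+1-j}\,\sigma\,2^{-l}\big(\lambda^{l-j}|z|\big)^2\leq\lambda\sigma\,(3/4)^{l-j}\,|z|\,.
$$
So $\Phi_{j,l}$ converges, as $l\to\infty$, to a holomorphic map $\Phi_j$ with $|\Phi_j(z)-z|\leq C\sigma|z|$. For $\epsilon$ small, $\Phi_j$ is injective on $B_{2^{j-2}}$ and maps this ball onto a set containing $B_{2^{j-3}}$.

The open sets $U_j=F_j^{-1}(B_{2^{j-2}})$ increase and exhaust $\C^n$. Since $\Phi_j=A_j^{-1}\Phi_{j+1}\circ T_j$, the formula
$$
w=(A_{j-1}\cdots A_0)^{-1}\,\Phi_j\circ F_j\quad\mbox{on }U_j
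$$
defines an injective open map $w\colon\C^n\to\C^n$. It is of class $W^{1,p}_{\rm loc}$ and satisfies $dw\circ J=i\,dw$. Its image contains the ball of radius $\lambda^{-j}2^{j-3}$ for every $j$, so $w$ is onto.
\end{proof}

\section{Proof of Theorem \ref{smoothing}}

\begin{proof}
We always work where $|h|$ is small, so that $J$ and $a$ are bounded.

\medskip
{\bf Claim 1.} {\em Equation \eqref{theflow} can be written as $Ph=Q$, where
\begin{equation}\label{eqh}
Q=\nabla h*\nabla h+\nabla J_0*\nabla h+\big(\Rm+\nabla^2J_0+\nabla J_0*\nabla J_0\big)*h\,.
\end{equation}
Along any solution,
\begin{equation}\label{eqN}
PN=-\cL_XN+\nabla J*\nabla N+\big(\nabla^2J+\nabla J*\nabla J+\Rm\big)*N\,.
\end{equation}}

The definitions give
$$
\theta^i(v^j)=J^i_l\,b^{jl}\,\Id-b^{ji}J=a^{ij}\,\Id+b^{ij}J\,.
$$
For any $TM$-valued form $A$ we have $\theta^i\wedge\iota_{v^j}A+\iota_{v^j}(\theta^i\wedge A)=\theta^i(v^j)A$. Since $b$ is skew, $b^{ij}\nabla_i\nabla_j$ is a curvature term, and we obtain
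\begin{equation}\label{weitz}
(\cD\cS+\cS\cD)A=a^{ij}\nabla_i\nabla_jA+\nabla J*\nabla A+\Rm*A\,.
\end{equation}

Let $Z$ be the second term on the right-hand side of \eqref{theflow}. Differentiating $N(U,JV)=-JN(U,V)$ shows that $\cS N$ anticommutes with $J$ up to a term $\nabla J*N$. Hence
$$
Z=\cS N+\nabla J*N\,.
$$
The forms $\theta^i$ are linear in $J$ and $J_0$ is integrable. So \eqref{basic} gives $\cD J_0=h*\nabla J_0$, and therefore
$$
N=\cD h+h*\nabla J_0\,,\qquad-\cL_XJ=\cD\cS h+\nabla J*\nabla h\,.
$$
Now \eqref{eqh} follows from \eqref{weitz} with $A=h$.

The Nijenhuis tensor is natural, so its derivative in the direction $\cL_XJ$ is $\cL_XN$. By \eqref{basic}, its derivative in the direction $Z$ is $\cD Z+\nabla J*Z$. Thus
\begin{equation}\label{preN}
\tfrac{\partial}{\partial t}N=-\cL_XN+\cD\cS N+\nabla J*\nabla N+\big(\nabla^2J+\nabla J*\nabla J\big)*N\,.
\end{equation}
We now use the Fr\"olicher--Nijenhuis bracket \cite{FN}. It satisfies $[J,J]=2N$, and the graded Jacobi identity gives $[J,N]=0$. Written with the torsion-free connection $\nabla$, the bracket of $J$ with a $TM$-valued $2$-form $A$ is $[J,A]=\cD A+\nabla J*A$. Hence
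$$
\cD N=\nabla J*N\,,
$$
and $\cS\cD N$ has the same form as the last two terms of \eqref{preN}. Applying \eqref{weitz} with $A=N$ proves \eqref{eqN}.

\medskip
{\bf Claim 2.} {\em The flow has a unique short-time solution with bounded derivatives, and {\rm (ii)} and {\rm (iii)} hold.}

\medskip
The Beltrami differential identifies the almost complex structures near $J_0$ with the small sections of the bundle of endomorphisms anticommuting with $J_0$. By Claim 1 and the chain rule, \eqref{theflow} becomes a quasilinear system for $\varphi$ with the uniformly elliptic scalar principal part $a^{ij}\nabla_i\nabla_j$.

Schauder theory on manifolds of bounded geometry (see \cite{Am}) and the contraction principle give a unique short-time solution with bounded derivatives of all orders. The existence time, and a $C^2$ bound on that time interval, depend only on the $C^3$-norm of $h(0)$ and on the bounds for the geometry. Applying this to the metric $r^{-2}g$, with time $t/r^2$, gives (iii).

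We have $|X|\leq C|\nabla h|$ and $|\nabla X|\leq C(1+|\nabla h|^2+|\nabla^2h|)$. So \eqref{eqN} implies the inequality in (ii). It follows that $P|N|^2\leq C'|N|^2$, with $C'$ depending on the solution. If $N$ vanishes at $t=0$, the maximum principle gives $N\equiv0$.

\medskip
{\bf Claim 3.} {\em If $\epsilon_0$ is small, then $|h|\leq C_0\epsilon$ and $|\nabla h|\leq C_1\epsilon\,t^{-1/2}$ as long as the solution exists and $t\leq1$.}

\medskip
Recall that $a\geq\frac12g^{-1}$. While $|h|$ stays below a small fixed constant, \eqref{eqh} gives
\begin{equation}\label{zero}
P|h|^2\leq-|\nabla h|^2+C|h|\big(|\nabla h|^2+|\nabla h|+|h|\big)\leq-\tfrac12|\nabla h|^2+C|h|^2\,.
\end{equation}
By the maximum principle $|h|\leq e^{Ct}\epsilon$. For $\epsilon_0$ small, the smallness assumption therefore persists up to $t=1$. This proves the first bound. Put $m=C_0\epsilon$.

Differentiating $Ph=Q$ we find
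$$
|P\nabla h|\leq C\big((1+|\nabla h|)|\nabla^2h|+|\nabla h|^3+|\nabla h|+|h|\big)\,,
$$
and so
\begin{equation}\label{one}
P|\nabla h|^2\leq-\tfrac12|\nabla^2h|^2+C\big(|\nabla h|^4+|\nabla h|^2+|h|^2\big)\,.
\end{equation}
Let $G=(\Lambda m^2+|h|^2)|\nabla h|^2$, with $\Lambda\geq1$. The cross term in $PG$ is at most
$$
Cm|\nabla h|^2|\nabla^2h|\leq\tfrac12\Lambda m^2|\nabla^2h|^2+C\Lambda^{-1}|\nabla h|^4\,.
$$
Together with \eqref{zero} and \eqref{one}, this yields
$$
PG\leq\Big(-\tfrac12+C\Lambda^{-1}+C\Lambda m^2\Big)|\nabla h|^4+C\Lambda\big(m^2|\nabla h|^2+m^4\big)\,.
$$
We choose first $\Lambda$ large and then $\epsilon_0$ small, and get
$$
PG\leq-\tfrac18|\nabla h|^4+Cm^4\leq-c\,m^{-4}G^2+Cm^4
$$
for some $c>0$. For $C''$ large, $C''m^4/t$ is a supersolution of this inequality on $(0,1]$. Hence $G\leq C''m^4/t$, which gives the second bound.

\medskip
{\bf Claim 4.} {\em The solution exists on $[0,1]$ and satisfies {\rm (i)}.}

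\medskip
Fix $(x,t)$ with $0<t\leq1$. Take a backward parabolic cylinder at $(x,t)$ whose radius is a small fixed multiple of $\sqrt t$, and rescale it to unit size in normal coordinates. By Claim 3, $h$ and its first space derivatives are $O(\epsilon)$ there. Each component of $h$ thus solves a scalar uniformly parabolic equation whose right-hand side is $O(\epsilon)$.

The Krylov--Safonov estimate bounds $h$, and hence $a$, in a H\"older norm. The interior $L^p$ and Schauder estimates, applied to the equation and to its derivatives, then bound all derivatives of $h$ at the centre (see \cite{Li} for these estimates). The bounds are $O(\epsilon)$, because every term of $Q$ contains a factor $h$ or $\nabla h$. Scaling back gives (i). In particular the $C^3$-norm of $h$ cannot blow up at a time $T\leq1$, and by Claim 2 the solution extends to $[0,1]$.

\medskip
It remains to prove (iv). We have $|h-\xi|\leq C\epsilon$ and $|\nabla a|\leq C(1+|\nabla h|)$. Integration by parts and \eqref{eqh} give
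\begin{align*}
\frac{d}{dt}\int_M\eta^2|h-\xi|^2
&=-2\int_M\eta^2a^{ij}\langle\nabla_ih-\nabla_i\xi,\nabla_jh\rangle\\
&\quad-2\int_M\nabla_i(\eta^2a^{ij})\langle h-\xi,\nabla_jh\rangle+2\int_M\eta^2\langle h-\xi,Q\rangle\\
&\leq-(1-C\epsilon)\int_M\eta^2|\nabla h|^2+C(\eta,\xi)\Big(1+\int_M|\eta|\,|\nabla h|\Big)\,.
\end{align*}
For $\epsilon_0$ small, the last line is bounded above by a constant depending only on $\eta$, $\xi$ and the background. Integrating in time completes the proof.
\end{proof}

\end{document}
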